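# Are the Small Scales Universal in the Stochastically Forced Burgers Equation?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the inviscid one-dimensional Burgers equation driven by a Gaussian force, white in time, with a $1/k$ spectrum. We prove that velocity increments over a distance $r$, divided by $r^{1/3}$, converge in law as $r\to0$ to a single self-similar process. This process depends neither on the initial data nor on the large scales of the force. We deduce that scaling is bifractal, with universal amplitudes below order three, and that the density of shocks stronger than $s$ is asymptotic to $6s^{-3}$. For orders $3\le p\le4$ we also obtain the subleading terms that can mimic multiscaling.

---

Kolmogorov's 1941 theory of turbulence [1] makes two predictions for the velocity increment $\delta u$ across a small distance $r$. The weaker one is that the structure function $S_p(r)=\langle|\delta u|^p\rangle$ is of order $r^{p/3}$. The stronger one is that $\delta u/r^{1/3}$ has a universal limiting law. The second can fail even where the first holds, because prefactors might oscillate in $\log r$ or remember how the fluid is stirred. Such a law also bears on the corrections to scaling, which decide what a fit over a finite range of $r$ measures. For the Navier–Stokes equation these questions are out of rigorous reach, so it is useful to have a nonlinear equation for which they can be answered.

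Here we answer them for the Burgers equation in the limit of vanishing viscosity,
$$\partial_tu+u\,\partial_xu=\partial_x\partial_tW,\tag{1}$$
$$W=\sum_{k\ge1}\frac{\sigma_k}{k}\,[B_k(t)\cos kx+B_k'(t)\sin kx],\qquad k\sigma_k^2=1+O(k^{-\alpha_0}).\tag{2}$$
The $B_k,B_k'$ are independent standard Brownian motions and $0<\alpha_0\le1$. Any finite number of the $\sigma_k$ may thus be chosen freely, and the unit amplitude is a choice of the unit of time. We write $u=\partial_x\psi$. The initial potential is any continuous $2\pi$-periodic function independent of the force. Angular brackets denote the expectation $E$ combined with the average over $x$, and $\delta u=u(x+r)-u(x)$.

Chekhlov and Yakhot [2] observed Kolmogorov scaling at low orders in this model, and a collapse of the laws of rescaled increments; see also Ref. [3]. Mitra, Bec, Pandit and Frisch [4] found apparent multiscaling at much higher resolution. They argued that the true exponents are $\min(p/3,1)$, hidden by a logarithm in $S_3$ and by a correction $S_4\approx Cr-Dr^{4/3}$. Their argument assumes that positive increments scale exactly and that shock strengths have an $s^{-3}$ distribution (see Ref. [5] for a review). For smooth forces there is a rigorous theory of the steady state [6], of the exponents [7] and of the third-order law [8]. For rough forces the closest rigorous work concerns the fluctuations of minimizing paths in Brownian and fractional Brownian potentials [9]. We know of no earlier proof that a small-scale limit exists for Eqs. (1) and (2).

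We establish this limit and the resulting expansions. Below, $C$ and $c$ are positive constants that may change from line to line, and
$$\varepsilon_r=C\exp\big[-c\sqrt{\log(1/r)}\big].$$
This rate beats every power of $\log(1/r)$ and is summable over dyadic scales.

*Theorem 1. There is a nonzero process $U(\xi)$, with stationary increments and self-similar of index $1/3$, with the following property. For every spectrum (2), every initial potential and every $t\ge1$, the increments $U_r(\xi)=r^{-1/3}[u(x+r\xi,t)-u(x,t)]$ satisfy*
$$|\langle g(U_r)\rangle-Eg(U)|\le\varepsilon_r.\tag{3}$$
*Here $g$ is any 1-Lipschitz function, bounded by one, of the values at $n$ points of $[-R,R]$. The constants depend only on $n$, $R$ and the spectrum.*

*Theorem 2. In any steady state, as $r\to0$,*
$$S_p(r)=r^{p/3}\big[E|U(1)|^p+O(\varepsilon_r)\big],\qquad 0<p<3,\tag{4}$$
$$S_3(r)=r\big[6\log(1/r)+6+6F_0+2E\,U(1)_+^3+O(\varepsilon_r)\big],\tag{5}$$
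$$S_p(r)=C_p\,r-r^{p/3}\big[D_p+O(\varepsilon_r)\big],\qquad 3<p\le4,\tag{6}$$
*and $S_p(r)/r\to C_p$ for all $p>3$. Here $F_0=\sum_k(\sigma_k^2-1/k)$, and $C_p\in(0,\infty)$ is the mean sum per unit length of the $p$th powers of the shock strengths. The $D_p$ depend only on the law of $U$ and are positive for $p$ close to 3. For the positive part of the increment, the analog of Eq. (4) holds for all $p>0$. The mean number $\mathcal N(s)$ per unit length of shocks stronger than $s$ satisfies*
$$\lim_{s\to0}s^3\mathcal N(s)=6.\tag{7}$$

We first derive bounds that are sharp up to logarithms. We then show that minimizing paths merge in finite time, so that at each scale a fixed fraction of the flow forgets its past. This gives Theorem 1, whose rate absorbs the logarithms. Several ideas are borrowed. Our moving frames are a version of the quasi-Lagrangian coordinates of Belinicher and L'vov [10]. Forcing paths to merge by modifying their environment goes back to Licea and Newman [11], and Bakhtin and Khanin [12] proposed coalescence as the source of large-scale universality. The contraction arguments adapt those of Doeblin and Harris [13].

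We begin by constructing the solution. For a centered Gaussian field $V(x,t)$, Brownian in time, a path $\eta\in H^1[0,1]$ and a time interval $I$, put
$$G_I(\eta)=\int_IV(\eta(t),dt),\qquad |\eta|=|\eta(0)|+\|\dot\eta\|_2 .$$
For a single Fourier mode the integral is defined by parts. Let $O_G(M)$ denote a variable that exceeds $zM$ with probability at most $Ce^{-cz^2}$. If $V(0,t)=0$, then
$$E|V(x,1)-V(y,1)|^2\le M^2\Big(\frac{|x-y|}{R}\Big)^{3/2}\text{ on }[-R,R]^2\ \Longrightarrow\ \sup_{I,\,|\eta|\le R}|G_I(\eta)|=O_G(M).\tag{8}$$
Indeed, the unit ball of $H^1$ is covered by $e^{C/\mu}$ uniform balls of radius $\mu$ [14]. The index set therefore has entropy at most $C\mu^{-4/3}$ at radius $\mu M$ in the canonical metric. The square root of this entropy is integrable, so Dudley's bound and Gaussian concentration [15] give (8).

The modes $k>\Lambda$ of $W(x,t)-W(0,t)$ satisfy (8) with $M=C\Lambda^{-1/4}R^{3/4}$. Almost surely, then, the series for $G$ converges along dyadic $\Lambda$, uniformly on bounded sets of paths, and $G$ grows sublinearly. We set
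$$\psi(x,t')=\min_y\,[\psi(y,t)+A(y,x)],\qquad A(y,x)=\min_\gamma\Big[\tfrac12\int_t^{t'}\dot\gamma^2+G_{[t,t']}(\gamma)\Big],\tag{9}$$
where $\gamma$ runs from $y$ to $x$. With a cutoff $\Lambda$ this is the vanishing-viscosity solution [6], and (9) is its uniform limit as $\Lambda\to\infty$.

A path attaining $A$ is a *geodesic*. It is a *minimizer* if $y$ also attains the first minimum. Replacing two paths by their pointwise minimum and maximum preserves their total action. Hence leftmost geodesics and minimizers exist, are ordered like their endpoints, and stay leftmost under restriction in time.

Fix a time interval of length two. We claim that there is $\Xi\ge1$, determined by the force there, with $E\exp(\Xi^c)<\infty$ and the following property. Put $\lambda_\tau=\Xi\log^4(2/\tau)$. For any periodic data, every minimizer of duration $\tau\le1$ from $y$ to $x$ is $C^1$, and
$$\operatorname{osc}\dot\gamma\le\lambda_\tau\tau^{1/2},\tag{10}$$
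$$A(y+h,x+h')\le A(y,x)+v(h'-h)+2(h^2+h'^2)/\tau+\lambda_\tau\tau^2\tag{11}$$
for all $h,h'$ and every value $v$ of $\dot\gamma$. If $\tau=1$, then also $|\dot\gamma|\le\Xi$.

To prove this, we use the *units of scale* $\ell$, in which length, time and potential are measured by $\ell$, $\ell^{2/3}$ and $\ell^{4/3}$. The noise becomes $W_\ell(x,t)=\ell^{-4/3}W(\ell x,\ell^{2/3}t)$. Its increments over a distance $d$ have variance at most $C\sum_kk^{-1}\min(d,1/\ell k)^2$. Thus (8) holds both with $M^2=CR^2\log(2/\ell)$ and with $M^2=C\ell^{-1/2}R^{3/2}$. Summing over dyadic $R$ gives
$$\sup_{I,\eta}\frac{|G_I(\eta)-G_I(0)|}{1+|\eta|}=O_G\big(\log^{3/2}(2/\ell)\big).$$
The noise seen from a fixed straight path $l$ has the same law. Take a union bound over dyadic $\tau=\ell^{2/3}$ and over grids of starting times, positions and slopes, with spacings $\tau/2$, $\ell$ and $\tau^{1/2}$. For all $l$, $\eta$ and $|I|\le\tau\le1$ we get
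$$|G_I(l+\eta)-G_I(l)|\le\Xi_0\log^2\!\Big(\frac{2+|\dot l|}{\tau}\Big)\big(\tau^2+\tau^{1/2}\sup|\eta|+\tau\|\dot\eta\|_2\big),\tag{12}$$
where $1\le\Xi_0=O_G(1)$.

Compare a minimizer with the straight path from the periodic copy of $y$ nearest to $x$. Using (12) at unit scale with $l\equiv x$, we find that its mean slope is at most $C\Xi_0/\tau$. For its chord $l$, the prefactor in (12) is then at most $\Theta=C\Xi_0^2\log^2(2/\tau)$. Comparison with the chord gives $\|\dot\gamma-\dot l\|_2\le C\Theta\tau$, and the two actions differ by at most $C\Theta^2\tau^2$. The mean slope on either half of the path thus differs from $\dot l$ by at most $C\Theta\tau^{1/2}$. Each half is again a minimizer, so repeated halving proves (10). Applying (12) to the straight path between the displaced endpoints proves (11), with $\Xi=C\Xi_0^4$.

Define $u(x,t)$ as the final velocity of the leftmost minimizer. Apply (11) with $h=0$ to its last piece, of duration $|h'|^{2/3}$. This shows that $u=\partial_x\psi$ almost everywhere. Adding the inequalities obtained at $x$ and $x+r$ gives
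$$u(x+r)-u(x)\le C\lambda_r r^{1/3}.\tag{13}$$
Since $\delta u$ has zero spatial mean, the spatial mean of $|\delta u|$ obeys the same bound. Let $y_\tau(x)$ be the position of the minimizer a time $\tau$ earlier. By (10),
$$\Big|u(x)-\frac{x-y_\tau(x)}{\tau}\Big|\le\lambda_\tau\tau^{1/2}.\tag{14}$$
The map $y_\tau$ is nondecreasing and $y_\tau(x)-x$ is periodic. Hence $u$ has one-sided limits and only downward jumps.

For $s\le2\Xi$ choose $\tau=cs^2\Xi^{-3}\log^{-8}(2+1/s)$, which makes the right side of (14) at most $s/4$. The increment of $y_\tau$ is nonnegative with mean $r$, so
$$\frac1{2\pi}\int|\delta u|\,1_{|\delta u|>s}\,dx\le\frac{4r}{\tau}= C\,\Xi^3\,r\,s^{-2}\log^8(2+1/s).\tag{15}$$
For larger $s$ the left side vanishes.

These bounds are uniform in the cutoff. The cutoff velocities therefore converge in every $L^p$ with $p<\infty$, and $u$ is a weak solution of (1). The evolution (9) is nonexpansive in the uniform norm and $|u|\le\Xi$, so steady states exist by time averaging. When studying a scale $r$, we may assume that $\lambda_\tau\le\lambda\equiv\log^C(1/r)$ for all $\tau\ge r^2$. This fails with a probability smaller than any power of $r$.

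We next remove the sweeping by large scales, whose acceleration diverges logarithmically. Work in the units of scale $\ell$, and let $W_\ell^<$ be the sum of the modes with $q=\ell k\le1$. A *frame* is a solution of $d\dot X=\partial_xW^<_\ell(X,dt)$, started from a position and velocity determined by the past. Translation by $X_t$ rotates each pair $(dB_k,dB_k')$ through an adapted angle. By Lévy's characterization, the translated noise is a copy of $W_\ell$ independent of the past.

Substitute $\gamma=X+\eta$ in (9) and integrate the cross term by parts. Up to a function of time, $\phi(h,t)=\psi(X_t+h,t)-\dot X_th$ then obeys (9) with a noise distributed as
$$\hat W_\ell(x,t)=W_\ell(x,t)-W_\ell(0,t)-x\,\partial_xW_\ell^<(0,t).\tag{16}$$
The equation for $(X,\dot X)$ has smooth, divergence-free vector fields with bounded derivatives and no Itô correction. Its flow therefore preserves area [16]. For every nonnegative functional $\mathcal H$ of a potential modulo constants, it follows that
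$$E\iint\mathcal H[\,h\mapsto\psi(x+h,t)-vh\,]\,dx\,dv=\iint E\,\mathcal H[\phi^{y,v}(\cdot,t)]\,dy\,dv.\tag{17}$$
Here $x$ and $y$ range over the period $L=2\pi/\ell$, and $\phi^{y,v}$ evolves under $\hat W_\ell$ from $\psi(y+h,0)-vh$.

Unlike $W_\ell$, the noise (16) has a limit as $\ell\to0$:
$$\hat W_0=\operatorname{Re}\int_0^\infty e_q(x)\,\mathcal B(dq,t),\qquad e_q(x)=q^{-3/2}\big(e^{iqx}-1-iqx1_{q\le1}\big).$$
The real and imaginary parts of $\mathcal B$ are independent, white in $q$ and Brownian in $t$. To realize $\hat W_\ell$ on the same space, replace $e_q$ by $(k\sigma_k^2)^{1/2}e_{\ell k}$ with $k=\lceil q/\ell\rceil$. In the norm $\|G\|=\sup_\eta|G_{[0,1]}(\eta)|/(1+|\eta|)^{3/2}$, the corresponding functionals satisfy
$$\|\hat G_\ell\|=O_G(1),\qquad\|\hat G_\ell-\hat G_0\|=O_G(\ell^c).\tag{18}$$

To check this, let $|x|,|y|\le R$ with $R\ge1$, and put $\Delta=(|x-y|/R)^{3/2}$. The squared increments of both integrands are at most $C\Delta R^{5/2}\min(q^{-1/2},q^{-3/2})$. For their difference, put $Q=\ell^{-1/4}$. The wave numbers outside $[1/Q,Q]$, those within $\ell$ of 1, and the deviation of $k\sigma_k^2$ from 1 contribute at most $C\ell^c\Delta R^{5/2}$ to the variance. Elsewhere $|\partial_q\partial_xe_q|\le CRQ^{3/2}$, and the contribution is at most
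$$C\Delta\min(R^{5/2},\ell R^4)\le C\Delta\,\ell^{1/6}R^{11/4}.$$
Now apply (8) and sum over dyadic $R$.

For any functional with $\|G\|\le Z$, comparison with the chord shows that a geodesic from $y$ to $x$ has $|\eta|\le C(1+|x|+|y|+Z^2)$. It also shows that, for every $\mu>0$,
$$\big|A(y,x)-\tfrac12(x-y)^2\big|\le CZ(1+|x|+|y|)^{3/2}+CZ^4\le\mu(x^2+y^2)+C_\mu(1+Z^4).\tag{19}$$

We shall also need the noise to imitate a kick. For $0\le z\le1$ define the wedge
$$\chi_z(x)=|x-z|-z+\frac{2x}{\pi}\int_0^1\frac{\sin qz}{q}\,dq .$$
Then $\chi_0(x)=|x|$ and $\chi_z(x)-\chi_z(z)\ge|x-z|/3$. For fixed $z$, real $M$ and $j\in\{0,1\}$,
$$\liminf_{\ell\to0}P\big(\|\hat G_\ell-M\chi_z(\eta(j))\|<1\big)>0.\tag{20}$$
Indeed, $\hat G_0$ is a Gaussian element of the separable Banach space of functionals that are $o(|\eta|^{3/2})$ and continuous under uniform convergence on each ball. Its support is the closure of its Cameron–Martin space [15]. The functions
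$$-\frac2\pi\operatorname{Re}\int_{1/Q}^Qe_q(x)\,q^{-1/2}e^{-iqz}\,dq$$
are Lipschitz, are bounded by $C(1+|x|)$, and tend locally uniformly to $\chi_z$ as $Q\to\infty$. Their averages along $\eta$ over short time intervals near $j$ lie in the Cameron–Martin space. Hence $M\chi_z(\eta(j))$ is in the support, and (18) gives (20).

We now show that geodesics merge. We need this in the following form, where $\hat A$ is the action for $\hat W_\ell$ over unit time.

*Lemma 1. There is an integer $n$ such that, for every small $\ell$, some cell $I\times J$ of the $n\times n$ grid on $[0,1]^2$ has the following property. With probability at least $1/2$, $\|\hat G_\ell\|\le C$ and $\hat A(y,x)$ is, on $I\times J$, the sum of a function of $y$ and a function of $x$.*

Consider first a single time step, in the units in which it has duration one. To a nonempty interval $Y$ attach the least $K\ge|Y|$ for which there is a $v$ with
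$$\psi(y+h)\le\psi(y)+vh+h^2+K^2\qquad(y\in Y,\ h\in\mathbb R).\tag{21}$$
This number does not depend on the frame. Let $Y'$ be an interval each of whose points is reached, at the end of the step, by a minimizer from $Y$. Start a frame from a point of $Y$ with velocity $v$. In this frame $Y\subset[-K,K]$ and $v=0$.

Suppose that $\|\hat G+M\chi_0(\eta(0))\|\le Z$ with $M\ge0$, and that a minimizer runs from $y\in Y$ to $x$. Compare its origin with $y+h$, where $h$ has the sign of $x-y$. By (19) and (21),
$$0\le\tfrac32h^2-(|x-y|+M)|h|+K^2+2MK+\mu\big[2x^2+y^2+(y+h)^2\big]+C_\mu(1+Z^4).$$
Taking $|h|=(|x-y|+M)/3$ and $\mu$ small yields
$$(|x-y|+M)^2\le C(K^2+MK+1+Z^4).\tag{22}$$
This is impossible if $K\le K_0$, $Z=1$ and $M$ is large. By (20), $Y'$ is therefore empty with probability at least $c_0(K_0)>0$ whenever $K\le K_0$.

Next take $M=0$ and $Z=\|\hat G\|$, so that (22) gives $|x|\le C(K+1+Z^2)$. By (19), the increment of the new potential from $x$ to $x+h$ is at most
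$$(x-y)h+\tfrac12h^2+\mu\big[2y^2+x^2+(x+h)^2\big]+C_\mu(1+Z^4).$$
Replacing $x-y$ by one fixed slope for all of $Y'$ costs at most $h^2/4+(|Y|+|Y'|)^2$. For small $\mu$ the total coefficient of $h^2$ is below $4/5$. Thus (21) holds for $Y'$ in the units of a step longer by any factor $\theta\in[1,5/4]$, with
$$K'\le K/4+C(1+Z^2+|Y|+|Y'|).$$
Choose $C_1\ge CE(1+Z^2)$ uniformly in the scale, and set $K_0=8C_1$. Give $Y$ the weight $m(Y)=1+c_0K/(2C_1)$, with $m(\emptyset)=0$. The probability that $Y'$ is nonempty is at most $1-c_0+c_0K/K_0$. Conditionally on the past, we obtain
$$E\,m(Y')\le(1-c_0/2)\,m(Y)+C(|Y|+E|Y'|).\tag{23}$$

Now realize $\hat W_\ell$ in a frame at scale $\ell$, and consider the leftmost geodesics from a fixed $y\in[0,1]$ at time 0. Divide the time interval $[1/2,1]$ into $N$ steps of durations $\tau_i=\tau_0\theta^i$, where $\theta>1$ is fixed with $\theta^3(1-c_0/2)<1$. At time $1/2$, partition $[-R,R]$ into intervals of length about $\tau_0^{3/2}$. The successor of an interval is the set of points of $[-R,R]$, one step later, whose geodesic passes through it. Successors are disjoint intervals, so their total length never exceeds $2R$.

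Let $m_i$ be the mean total weight after $i$ steps. At time $1/2$, (19) bounds the increments of the potential from points of $[-R,R]$ by $Ch^2+C_R(1+Z^4)$. Hence $EK\le C/\tau_0$ in the units of the first step, and $m_0\le C\tau_0^{-5/2}$. By (23),
$$m_{i+1}\le(1-c_0/2)\,m_i+C\tau_i^{-3/2},$$
so $\tau_i^3m_i$ stays bounded. Since $\tau_N\ge(\theta-1)/2$, we get $m_N\le C$ uniformly in $N$. Let $N\to\infty$ and use Fatou's lemma. The leftmost geodesics from $y$ that stay in $[-R,R]$ until time 1 occupy, on average, at most $C$ distinct points at time $1/2$.

Choose $R$ so that, on an event $\|\hat G_\ell\|\le C$ of probability at least $3/4$, all geodesics with endpoints in $[0,1]$ stay in $[-R,R]$. The midpoint of the leftmost geodesic is nondecreasing in both endpoints. On this event it takes a bounded mean number of values when $y$ is fixed. The same holds when $x$ is fixed, because the noise is reversible in time. The mean number of grid cells on which the midpoint is not constant is therefore at most $Cn$. For large $n$, some cell has this defect with probability at most $1/4$. Splitting the action at the common midpoint proves Lemma 1.

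We can now show that part of the flow forgets its past. A *window* of length $w$ is the restriction of $\psi(x+\cdot,t)$ to $[0,w]$, minus its chord, with $x$ uniformly distributed.

*Lemma 2. For every small $w$ there is a probability measure $\pi_w$ such that, for any initial potential, the law of the window at time $C_2w^{2/3}$ is at least $c\,\pi_w$. The constants $C_2$ and $c$ do not depend on $w$.*

Use the scale $\ell=nw$ and the time interval $[0,2]$. Let $I\times J$ be the cell of Lemma 1 and $z$ the center of $I$. Let $\mathcal E$ be the event that $\hat W_\ell$ realizes (20) with $j=1$ during $[0,1]$, and Lemma 1 during $[1,2]$. For fixed $M$, independence gives $P(\mathcal E)\ge c$.

Call the data $\phi$ *centered* if $\phi(y)+y^2/16$ attains its minimum at some $y_0\in[-1,1]$. On $\mathcal E$, consider the cost of passing through $y$, $z'$ and $x\in J$ at times 0, 1 and 2. After subtracting $\phi(y_0)+M\chi_z(z)$, this cost is, by (19), at least
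$$-\tfrac1{16}y^2+\tfrac12(z'-y)^2+\tfrac12(x-z')^2-\mu(y^2+2z'^2)-C_\mu+\tfrac M3|z'-z|\ \ge\ \tfrac M3|z'-z|-C.$$
At $(y,z')=(y_0,z)$ it is at most $C$. These constants do not depend on $M$, so a large $M$ forces $z'\in I$. By Lemma 1, the potential on $J$ at time 2 then equals $\hat A(z,\cdot)$ plus a constant, where $\hat A$ is the action over $[1,2]$. This function is the same for all centered data, and its mean slope on $J$ is at most some $C_3$ in modulus.

For each $\xi$, let $y(\xi)$ minimize $\psi(y,0)+(y-\xi)^2/16$. The data $\phi^{y,v}$ are centered if $|y-y(\xi)|\le1$ and $v=(\xi-y)/8$. These pairs $(y,v)$ fill an area $L/4$ per period. In (17), take $\mathcal H$ to be a nonnegative function of the window on $J$, times the indicator that the mean slope on $J$ lies in $[-C_3,C_3]$. The left side is $2C_3L$ times the average of that function. The right side is at least $(L/4)P(\mathcal E)$ times its conditional mean at $\hat A(z,\cdot)$ given $\mathcal E$. This proves Lemma 2.

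We iterate Lemma 2 across scales. Fix a measurable function $\mathcal F$ of windows of length $r$, with values in $[0,1]$. Let $\Phi_t(\psi_0)$ be its average at time $t$ for the initial potential $\psi_0$, and put $\omega(t)=\sup\Phi_t-\inf\Phi_t$. By the Markov property, the intervals $[\inf\Phi_t,\sup\Phi_t]$ decrease with $t$.

Set $\kappa=\exp[-\sqrt{\log(1/r)}]$ and fix a small $\alpha>0$. Given $r^{2/3}\le\tau\le r^{2(1-\alpha)/3}$, choose $w$ dividing $2\pi$ so that $T=w^{2/3}$ satisfies $\kappa\le\tau/T\le2\kappa$. Let $\psi_1$ be the solution at time $C_2T$, and let $\psi^{[x]}$ be the $w$-periodic extension of its window on $[x,x+w]$. We claim that, outside the negligible event above,
$$\Phi_\tau(\psi_1)=\frac1{2\pi}\int\Phi_\tau(\psi^{[x]})\,dx+O(\kappa^{1/2}).\tag{24}$$

Let $v(x)$ be the mean of $u_1=\partial_x\psi_1$ over $[x,x+w]$. Apply the Hardy–Littlewood maximal inequality to the monotone map $y_T$ in (14). For all but a fraction $C\kappa^{1/2}$ of the points $x$,
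$$|u_1(x+y)-v(x)|\le C\kappa^{-1/2}(w+|y|)/T\qquad\text{for all }y.$$
For such $x$, view the evolution of $\psi_1$ from the line $x+v(x)t$. Drive $\psi^{[x]}$ with the noise seen from this line, which has the original law. The two data agree on $[0,w]$ up to a constant, and both have slopes obeying the last bound.

By (11), applied to short initial pieces, the initial speed of a minimizer is at most the local Lipschitz constant of the data. By (10), a minimizer from $y$ thus moves at most $C\kappa^{1/2}(w+|y|)$ in time $\tau$. The two solutions therefore agree on $[0,w]$, except within $C\kappa^{1/2}w$ of its ends. Since $r\le\kappa w$, it follows that
$$\Phi_\tau(\psi^{[x]})=H(x+\tau v(x))+O(\kappa^{1/2}),$$
where $H(z)$ is the mean of $E[\mathcal F\,|\,\psi_1]$ over positions in $[z,z+w]$.

The map $x\mapsto x+\tau v(x)$ has degree one, so $\int H(x+\tau v)(1+\tau v')\,dx=\int H\,dx$. By (13), the mean of $\tau|v'|$ is at most $C\lambda\kappa\le\kappa^{1/2}$. This proves (24).

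The integrand in (24) is a function of the window of length $w$, with values between $\inf\Phi_\tau$ and $\sup\Phi_\tau$. Lemma 2 therefore gives
$$\omega(C_2T+\tau)\le(1-c)\,\omega(\tau)+C\kappa^{1/2}.$$
Each step multiplies the time by at most $C/\kappa$. Starting from $r^{2/3}$, we can make at least $c\alpha\sqrt{\log(1/r)}$ steps, and so
$$\omega(t)\le\varepsilon_r\qquad\text{for }t\ge r^{2(1-\alpha)/3}.\tag{25}$$

It remains to compare different scales and different spectra. Rescale the window to the units of scale $r$, and assume that $\mathcal F$ is 1-Lipschitz in the uniform norm. Take $\rho\in[r^{2\alpha},r^\alpha]$ and $\ell=r/\rho$. By (25), at a cost $\varepsilon_r$ we may start from $\psi=0$ and run for unit time at scale $\ell$. In (17), the solutions $\phi^v$ then start from $-vh$.

By (19), the mean slope of $\phi^v(\cdot,1)$ on $[0,1/\rho]$ is $-v+O(Z\rho^{-1/2}+Z^4\rho)$ for $|v|\le1/\rho$. Take $\mathcal H$ to be $\mathcal F$, evaluated on $[0,\rho]$, times the indicator that this slope is at most $1/\rho$ in modulus. Then (17) gives
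$$\langle\mathcal F\rangle\ge\frac\rho2\int_{-1/\rho}^{1/\rho}E\,\mathcal F[\phi^v]\,dv-C\rho^{1/2}-\varepsilon_r .$$
The same inequality for $1-\mathcal F$ gives the matching upper bound.

Now replace $\hat W_\ell$ by $\hat W_0$. The relevant minimizers have $|\eta|\le C(1/\rho+Z^2)$, where $Z$ bounds both norms. By (18), the potential on $[0,\rho]$ changes by at most $C\rho^{-3/2}\ell^c$ in the mean, and $\mathcal F$ by at most $C\rho^{-3}\ell^c$. For small $\alpha$ this is bounded by a positive power of $r$.

Thus $\langle\mathcal F\rangle$ is within $\varepsilon_r$ of a number that depends only on $\mathcal F$ and $\rho$. The single value $\rho=r^{2\alpha}$ serves for every scale in $[r^2,r]$. The laws of rescaled windows are therefore Cauchy in the bounded-Lipschitz metric, with rate $\varepsilon_r$. Their limit is independent of the data and of the spectrum.

By (13), replacing $u/r^{1/3}$ by the difference quotient of the rescaled potential over a length $\mu$ makes a mean error of at most $C\mu^{1/3}\log^4(1/\mu r)$. This quotient has Lipschitz constant $C/\mu$. Choosing $\mu=\varepsilon_r^{1/2}$ proves (3). The increments of $U$ are stationary because $x$ is uniform, and self-similarity follows from $U_r(\theta\xi)=\theta^{1/3}U_{\theta r}(\xi)$. That $U\ne0$ will follow from the third-order law below.

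We turn to Theorem 2, for which (3) must be extended to unbounded functions. Let $g$ be a Hölder-continuous function of finitely many increments, with a Hölder constant of at most polynomial growth. Then
$$\langle|g(U_r)|^{1+\mu}\rangle\le\log^C(1/r)\text{ for some }\mu>0\ \Longrightarrow\ \langle g(U_r)\rangle=Eg(U)+O(\varepsilon_r).\tag{26}$$
Indeed, $\langle|U_r|\rangle\le\log^C(1/r)$. By (3) and Strassen's theorem [17], there is a coupling with $|g(U_r)-g(U)|\le\varepsilon_r$ outside an event of probability $\varepsilon_r$. Hence $P(|g(U)|>2z)\le z^{-1-\mu}\log^C(1/r)+\varepsilon_r$ for large $z$. Taking $\log(1/r)$ to be a large multiple of $\log^2z$ shows that $E|g(U)|^{1+\mu/2}<\infty$. Hölder's inequality on the exceptional event now gives (26).

Together with (15), this proves (4). Together with (13), it proves the statement on positive increments.

Higher orders require a bound on two neighboring increments. Averaging a steady state over translations and over the symmetry $u(x)\to-u(-x)$ changes none of the quantities in Theorem 2, so we assume both invariances. Use the units of scale $r$. For fixed $\rho_1,\rho_2\in[0,2]$, put $a=u(x)-u(x-\rho_1)$ and $b=u(x+\rho_2)-u(x)$. We claim that, up to a term smaller than any power of $r$,
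$$P(|a|>s,\ |b|>s')\le\lambda^C(ss')^{-3}\qquad(s,s'\ge1).\tag{27}$$
By symmetry and (15), we may suppose $s\ge s'\ge\lambda^2$. We may also suppose $s\le2\lambda r^{-1/3}$, since $|u|\le\Xi$ in the original units. By (13), both increments are negative on the event in (27).

Set $\tau=(s'/\lambda^2)^2$, and let $y(x,t)$ be the position at time 0 of the leftmost minimizer to $(x,t)$. For $\tau\le t\le3\tau$, (14) reads $u=(x-y)/t+O(s'/\lambda)$. Suppose that the event occurs at $(x,t)$ with $\tau\le t\le2\tau$, and put $y_0=y(x,t)$. We show that no leftmost minimizer starting in
$$Y=[y_0-s\tau/4,\ y_0+s'\tau/4]$$
survives until time $t+128/s$.

The interval $Y$ lies strictly between $y(x-\rho_1,t)$ and $y(x+\rho_2,t)$. At time $t$, a minimizer from $Y$ is therefore at a point $x'$ with $|x'-x|\le2$, and its velocity is $v\le u(x)+s/3$. By (13), $u\ge v-C\lambda$ on $[x'-4,x']$. Also by (13), $u\ge u(x-\rho_1)-C\lambda\ge v+s/2$ on $[x'-8,x'-4]$. Thus
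$$\psi(x'-8,t)-\psi(x',t)\le-8v-2s+C\lambda .$$
By (11), starting the next piece, of duration $128/s$, from $x'-8$ raises its action by at most $8v+s+C\lambda$. The total change is negative, so the path is no longer a minimizer.

Partition the circle at time 0 into cells of length between $s'\tau/8$ and $s'\tau/4$. For a given cell, consider the points $(x,t)$ at which the event occurs and $y(x,t)$ lies in the cell. By the preceding argument, they span a time of at most $128/s$ and, at each time, a length of at most 4.

Each cell that contributes lies in a gap of the range of $y(\cdot,3\tau)$ of length $j\ge s\tau/4$. Such a gap corresponds to a shock of strength at least $j/(4\tau)$. Letting the separation tend to zero in (15), we find that these gaps have total length at most $\lambda^C\tau s^{-2}$ per unit length. The event therefore occupies a fraction of space-time of at most
$$\frac{\lambda^C\tau s^{-2}}{s'\tau}\cdot\frac{C}{s\tau}\le\lambda^{C'}(ss')^{-3}.$$
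Stationarity gives (27). Integrating it, and using $|u|\le\Xi$ for increments above $1/r$, we obtain
$$\big\langle(1+|a|)^\beta(1+|b|)^\beta\big\rangle\le\log^C(1/r)\qquad(\beta<3).\tag{28}$$

Consider now the orders above three and the distribution of shock strengths. For complex $p$ with $1<\operatorname{Re}p<4$, the modulus of $|a+b|^p-|a|^p-|b|^p$ is at most $C\max(|a|,|b|)^{\operatorname{Re}p-1}\min(|a|,|b|)$. By (26) and (28), locally uniformly in this strip,
$$S_p(2r)-2S_p(r)=r^{p/3}[d_p+O(\varepsilon_r)],\tag{29}$$
where
$$d_p=E\big[\,|U(2)|^p-|U(1)|^p-|U(2)-U(1)|^p\,\big]$$
is analytic and universal.

For $\operatorname{Re}p>3$ we have $S_p(r)/r\to C_p$. Indeed, $u$ has one-sided limits, so $r^{-1}\int g(\delta u)\,dx$ tends to the sum of $g$ over the jumps whenever $g$ is continuous and vanishes near zero. The bound (15) controls the small increments and justifies taking expectations. Summing (29) over the scales $2^{-j}r$ gives, for $3<\operatorname{Re}p<4$,
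$$\frac{S_p(r)}r-C_p=r^{p/3-1}\Big[\frac{d_p}{2^{p/3}-2}+O(\varepsilon_r)\Big].\tag{30}$$
This is (6) for $p<4$, with $D_p=-d_p/(2^{p/3}-2)$.

Because $\varepsilon_r$ is summable over dyadic scales, the remainder in (30) extends continuously to $\operatorname{Re}p=3$. The only possible singularities of $C_p$ on that line are simple poles at $p=3+i\theta$ with $2^{i\theta/3}=1$. The residue there is $-3d_p\,r^{i\theta/3}/(2\log2)$. It cannot depend on $r$, so it vanishes unless $\theta=0$.

We now use the Wiener–Ikehara theorem [18]. Suppose that $N$ is nondecreasing, that $\int_0^\infty e^{-px}dN(x)$ converges for $\operatorname{Re}p>3$, and that its difference from $\mathcal A/(p-3)$ extends continuously to $\operatorname{Re}p=3$. Then $e^{-3x}N(x)\to\mathcal A/3$. We take $N(x)=\mathcal N(e^{-x})$; shocks stronger than one add only an entire function to $C_p$. Hence
$$s^3\mathcal N(s)\to-\frac{d_3}{2\log2}.\tag{31}$$

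The constant $d_3$ is fixed by the exact third-order relation [3,4]. Stationarity of $\langle u(x)u(x+r)\rangle$ in the weak form of (1) gives
$$\langle\delta u^3\rangle=-6\int_0^rF(y)\,dy,\qquad F(y)=\sum_k\sigma_k^2\cos ky=\log(1/y)+F_0+O(y^{\alpha_0}).$$
As in Ref. [4], we write $S_3=-\langle\delta u^3\rangle+2\langle(\delta u)_+^3\rangle$. The scaling of the last term has been proved above, so (5) follows.

Comparing (5) with (29) gives $d_3=-12\log2$. This proves (7) and the positivity of $C_p$. It shows that $U\neq0$, which completes Theorem 1. By continuity it also gives $D_p>0$ for $p$ close to 3. For these orders the local slope $\log_2[S_p(2r)/S_p(r)]$ approaches 1 from below, at the slow rate $r^{p/3-1}$. At $p=3$ it equals $1-1/\log(1/r)+O(\log^{-2}(1/r))$.

The fourth order needs one more step, because $S_4(2r)-2S_4(r)$ contains $\langle a^3b\rangle$, which (28) just fails to control. An exact identity eliminates this term. Let $u_1,u_2,u_3$ be the velocities at three successive points with separations $\rho$ and $\rho'$, and put $a=u_2-u_1$, $b=u_3-u_2$. The force does not contribute to the evolution of $\langle u_1u_2u_3\rangle$, since $\langle u\rangle=0$. Stationarity therefore gives, in the sense of distributions,
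$$\partial_\rho\langle a\,u_1u_2u_3\rangle+\partial_{\rho'}\langle b\,u_1u_2u_3\rangle=0 .$$
Put $\Gamma(\rho,\rho')=\langle a^3b\rangle$, $\Pi(\rho,\rho')=S_4(\rho)+2\Gamma(\rho,\rho')$ and $f(\rho)=\langle u(x)^3u(x+\rho)\rangle$. Reflection symmetry makes $f$ even, and gives $\langle ab^3\rangle=\Gamma(\rho',\rho)$ and $\langle a^3(u_1+u_2)\rangle=0$. Expanding the cubes, we find
$$\Pi(\rho,\rho')=-6\langle a\,u_1u_2u_3\rangle+2f(\rho')-2f(\rho+\rho'),$$
$$\Pi(\rho',\rho)=6\langle b\,u_1u_2u_3\rangle+2f(\rho)-2f(\rho+\rho').$$
Hence $\partial_\rho\Pi(\rho,\rho')=\partial_{\rho'}\Pi(\rho',\rho)$. All these functions are continuous, so we may integrate over $[0,r]\times[0,2r]$:
$$\int_0^{2r}\Pi(r,\rho)\,d\rho=\int_0^r\Pi(2r,\rho)\,d\rho.\tag{32}$$

Now let $a$, $b$ and $b_\rho$ be consecutive increments over lengths $r$, $r$ and $\rho$. Then
$$\Gamma(2r,\rho)=\Gamma(r,r+\rho)-\Gamma(r,r)+\Gamma(r,\rho)+3\langle ab(a+b)b_\rho\rangle .$$
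With $\mathcal Q=r^{-1}\int_0^r\langle ab(a+b)b_\rho\rangle\,d\rho$, Eq. (32) becomes $S_4(2r)-2S_4(r)=2\Gamma(r,r)-6\mathcal Q$. By the binomial formula, the same difference equals $8\Gamma(r,r)+6\langle a^2b^2\rangle$. Eliminating $\Gamma$ yields
$$S_4(2r)-2S_4(r)=-2\langle a^2b^2\rangle-8\mathcal Q.\tag{33}$$

We have $|ab(a+b)b_\rho|\le C[a^2b^2+a^2(b+b_\rho)^2+b^2b_\rho^2]$, and each product on the right involves two adjacent increments. Thus (28), with $\beta=5/2$, allows us to apply (26) uniformly in $\rho$. Summing over dyadic scales as before proves (6) for $p=4$, with
$$D_4=\frac{2}{2^{4/3}-2}\,E\Big[a^2b^2+4ab(a+b)\int_0^1\big(U(2+\xi)-U(2)\big)\,d\xi\Big],\tag{34}$$
where now $a=U(1)$ and $b=U(2)-U(1)$. This completes the proof of Theorem 2.

In conclusion, the small scales of the Burgers equation with $1/k$ forcing have a universal law. This law fixes the amplitudes of the structure functions below order three, including the Kolmogorov constant $EU(1)^2$, and the first correction to the shock contribution for $3<p\le4$. The bifractality, the $s^{-3}$ law and the logarithmic artifact proposed in Ref. [4] all follow. One assertion of that work remains unproved. We have shown that $D_4$ exists and is universal, but we have not shown from (34) that it is positive.
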